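# Connes' rigidity conjecture fails for hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we construct $n$ pairwise non-quasi-isometric ICC word-hyperbolic groups with property (T) that have the same complex group $*$-algebra and the same canonical trace. Their group factors are therefore isomorphic, as are their reduced and their full $C^*$-algebras. From these groups we obtain $n$ pairwise non-commensurable, torsion-free, finitely presented ICC groups with property (T) and isomorphic group factors.

## 1. Introduction

A countable group $G$ is *W\*-superrigid* if $L(G)\cong L(G')$ implies $G\cong G'$. Connes [Co] conjectured that every ICC group with property (T) is W\*-superrigid.

**Known positive results.** The first W\*-superrigid groups are due to Ioana, Popa and Vaes [IPV], and the first with property (T) to Chifan, Ioana, Osin and Sun [CIOS]. Donvil and Vaes found groups that are superrigid up to virtual isomorphism [DV1] and among discrete quantum groups [DV2]. OpenAI [OA2] has announced W\*-superrigidity, including its virtual form, for ICC property (T) lattices over local fields of characteristic zero. This covers cocompact ICC lattices in $\mathrm{Sp}(m,1)$, $m\geq2$, which are hyperbolic groups.

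**Known counterexamples.** The general conjecture was disproved in 2026.

- OpenAI [OA1] and Zhou [Zh] used semidirect products with infinite abelian 2-groups. The first construction gives infinitely many groups with the same factor.
- A preprint of Anthropic [An] shows that $\mathbb Z^4\rtimes \mathrm{Sp}_4(\mathbb Z)$ has the same factor as a nonsplit extension. These two groups are commensurable, as is any pair obtained by restricting to a torsion-free subgroup of $\mathrm{Sp}_4(\mathbb Z)$.

All these examples depend on the Fourier transform of an infinite abelian normal subgroup. They leave open whether the conjecture holds for hyperbolic groups, or more generally for groups with trivial amenable radical. They also leave open whether it holds up to commensurability for torsion-free groups. We answer these questions negatively.

**Theorem A.** *For every $n\ge2$ there are ICC, virtually torsion-free, word-hyperbolic groups $G_1,\dots,G_n$ with property (T) such that:*

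1. *the $*$-algebras $\mathbb C[G_j]$ are isomorphic by isomorphisms preserving the canonical traces;*
2. *no two of the groups are quasi-isometric.*

*In particular, $L(G_i)\cong L(G_j)$, $C_r^*(G_i)\cong C_r^*(G_j)$ and $C^*(G_i)\cong C^*(G_j)$ for all $i,j$.*

**Theorem B.** *For every $n\ge2$ there are $n$ torsion-free ICC groups with property (T) and finite classifying spaces that have isomorphic group factors, and no two of which have isomorphic finite index subgroups.*

Passing to torsion-free finite index subgroups in Theorem A gives the following.

**Corollary C.** *For every $n$ there are $n$ pairwise non-quasi-isometric torsion-free hyperbolic groups with property (T) whose group factors are finite index subfactors of a single $\mathrm{II}_1$ factor.*

Thus the virtual form of the conjecture fails even for torsion-free hyperbolic groups. We do not decide whether two non-isomorphic property (T) groups that are both torsion-free and hyperbolic can have isomorphic factors.

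The factor in Theorem A has no Cartan subalgebra [CS], so its isomorphisms cannot come from conjugacy or orbit equivalence of free actions. An explicit pair of non-isomorphic hyperbolic counterexamples is already given in Proposition 6.

**Method and credits.** Donvil and Vaes [DV2, Section 3] isolated *relative rigidity* as an ingredient of superrigidity: a group law should be recoverable from a given set of its automorphisms. We start from a finite failure of this property. It uses the carry law relating $\mathbb Z/4$ and $(\mathbb Z/2)^2$, which also underlies [OA1].

We place this finite example in the vertex groups of a negatively curved triangle of groups, modelled on the groups in [EJ, CCKW]. The isomorphism is then defined locally and needs no normal subgroup. A counting argument shows that it preserves the trace, even after further relations are imposed. A Dehn filling records the finite group law in an intersection pattern of cosets, which quasi-isometries must preserve, in the spirit of [MSW].

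For Theorem B we lift the carry law to a real vector space. Related uses of fundamental domains and of several normal translation subgroups appear in [An] and [CD], respectively.

## 2. Automatic preservation of the trace

**Lemma 1.** *Let $G$ and $G'$ be groups of units of a complex algebra $\mathcal A$, each a linear basis of $\mathcal A$. Let $\tau,\tau'$ be the coefficients of $1$ in these two bases. Suppose that finite families $(s_i)_{i\in I}$ and $(s'_i)_{i\in I}$ generate $G$ and $G'$ as monoids, and that*
$$s_i=\sum_{l\in I}u_{il}s'_l$$
*for a unitary matrix $u$. Then $\tau=\tau'$.*

*Proof.* Fix $r$. For $\alpha\in I^r$, let $s_\alpha$ and $s'_\alpha$ be the corresponding products. Define vectors in $\ell^2(I^r)$ by
$$\xi_\alpha=\tau(s_\alpha),\qquad \xi'_\alpha=\tau'(s'_\alpha),\qquad \eta_\alpha=\tau'(s_\alpha).$$
We have $\eta=u^{\otimes r}\xi'$, so $\|\eta\|=\|\xi'\|$. If $\xi_\alpha\ne0$, then $s_\alpha=1$ and $\xi_\alpha=\eta_\alpha=1$. Hence
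$$\|\xi'\|^2=\|\eta\|^2=\|\xi\|^2+\|\eta-\xi\|^2 .$$
By symmetry $\|\xi\|\ge\|\xi'\|$. Thus $\eta=\xi$ for every $r$, and the two functionals agree on $G$. ∎

The families may contain repetitions, so the hypothesis passes to common quotients.

## 3. Several group laws on one finite set

Fix $n\ge2$, put $q=2^{n+3}$, and let $k=\mathbb F_q$. Put $\varphi_1=0$. For $2\le j\le n$, choose an additive subgroup of $k$ of order $2^{j-2}$, and let $\varphi_j$ be the monic polynomial having its elements as simple roots. Each $\varphi_j:k\to k$ is additive, and $\varphi_2(x)=x$. The formula
$$(x,y)+_j(x',y')=(x+x',\ y+y'+\varphi_j(xx'))$$
defines an abelian group law on $k^2$ with neutral element $(0,0)$.

Let $\mathcal P$ be the space of polynomial functions $k\to k$ of degree at most $3$. Let $\mathcal Q$ be the additive span of all $\varphi_j(ff')$, where $f,f'\in\mathcal P$ and $1\le j\le n$. Both spaces are translation invariant, and $\mathcal P\subset\mathcal Q$. Their elements have degree at most $6\cdot2^{n-2}<q/4$.

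Regard $\mathcal C=\mathcal P\times\mathcal Q$ as a set of maps $k\to k^2$. It is a group under each pointwise law $+_j$. Translations of $k$ act by automorphisms of all these laws. A nonzero element of $\mathcal C$ has fewer than $q/4$ zeros.

Let $E_j$ be the character group of $(\mathcal C,+_j)$. For $t\in k$, let $A_{j,t}<E_j$ consist of the characters that factor through evaluation at $t$.

**Lemma 2.**

(a) *For distinct $t_1,\dots,t_4$, multiplication $A_{j,t_1}\times\dots\times A_{j,t_4}\to E_j$ is injective.*

(b) *For every $t_0$, the subgroups $A_{j,t}$ with $t\ne t_0$ generate $E_j$.*

(c) *The groups $E_1,\dots,E_n$ have the same order and are pairwise non-isomorphic.*

*Proof.* By interpolation, evaluation at four points maps $\mathcal C$ onto $(k^2)^4$. Evaluation at $q-1$ points is injective. Dualizing gives (a) and (b).

Doubling in $(\mathcal C,+_j)$ is the map $(f,g)\mapsto(0,\varphi_j(f^2))$. Its image is trivial for $j=1$. For $j\ge2$, we have $\varphi_j(f^2)=0$ exactly when $f$ is a constant whose square lies in $\ker\varphi_j$. The image then has order $q^4/2^{j-2}$. This proves (c). ∎

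Let $\Delta_j$ be the simple, unlabelled Cayley graph of $E_j$ with respect to $\bigcup_t A_{j,t}\setminus\{1\}$.

**Lemma 3.** *The graphs $\Delta_1,\dots,\Delta_n$ are pairwise non-isomorphic.*

*Proof.* Every edge has a unique direction $t\in k$. Consecutive edges of an induced 4-cycle have different directions, because cosets of $A_{j,t}$ are cliques. By Lemma 2(a), no direction occurs exactly once in such a cycle. It follows, again from Lemma 2(a), that the induced 4-cycles are precisely the parallelograms
$$x,\ xa,\ xaa',\ xa'\qquad(1\ne a\in A_{j,t},\quad 1\ne a'\in A_{j,t'},\quad t\ne t').$$
A graph isomorphism $\sigma:\Delta_j\to\Delta_i$ therefore satisfies
$$\sigma(xa')^{-1}\sigma(xa'a)=\sigma(x)^{-1}\sigma(xa).$$
By Lemma 2(b), $\sigma(x)^{-1}\sigma(xa)$ is independent of $x$, first for $a\in\bigcup_tA_{j,t}$ and then for all $a\in E_j$. So $x\mapsto\sigma(1)^{-1}\sigma(x)$ is a group isomorphism, and $i=j$. ∎

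Write $A_j=A_{j,0}$ and $F_j=E_j\rtimes k$. The projection $\mathcal C\to\mathcal P$ is a homomorphism for every $+_j$, so $\widehat{\mathcal P}<E_j$. Let $V<\widehat{\mathcal P}$ consist of the characters that depend only on $f(0)$. Thus $V\cong(k,+)$ and $V<A_j$ for all $j$.

For a finite group $A$, write $p_A=|A|^{-1}\sum_{a\in A}a$.

**Lemma 4.** *Let $(F,A)$ be $(F_j,A_j)$ or $(\widehat{\mathcal P}\rtimes k,V)$, and let $B=k<F$. Then $A$ and $B$ generate $F$, their coset graph has girth at least $8$, and $\|p_Ap_B-p_F\|<1/2$.*

*Proof.* We treat $F_j$. The other case is identical, with $\mathcal P$ in place of $\mathcal C$. Generation follows from Lemma 2(b).

A cycle of length $2r\le6$ gives a relation $a_1b_1\cdots a_rb_r=1$ with nontrivial $a_i\in A$ and $b_i\in B$. Then $\sum b_i=0$, and the $r$ partial sums $0,b_1,\dots,b_1+\dots+b_{r-1}$ are distinct. Moving the $b_i$ to the right contradicts Lemma 2(a).

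Identify $\mathbb C[F_j]$ with $C(\mathcal C)\rtimes k$. Then $p_A$ is the indicator function of $\{c:c(0)=0\}$, and $p_F=\delta_0p_B$. If $\nu(c)$ is the proportion of points at which $c$ vanishes, then $p_Bp_Ap_B=\nu p_B$. Therefore
$$\|p_Ap_B-p_F\|^2=\|(\nu-\delta_0)p_B\|<1/4 .\qquad∎$$

## 4. Hyperbolic triangle groups with a common algebra

Let $B,B'$ be two copies of $(k,+)$. Put $H=\widehat{\mathcal P}\rtimes B'$, and identify $B$ with the copy of $V$ in $H$. Define $T_j$ as the colimit of the triangle of groups with trivial face group, edge groups $A_j,B,B'$, and vertex groups
$$\langle A_j,B\rangle=E_j\rtimes B,\qquad \langle A_j,B'\rangle\cong E_j\rtimes B',\qquad \langle B,B'\rangle=H .$$
The first two vertex groups are separate copies of $F_j$, glued only along $A_j$. From now on, $E_j<T_j$ means the subgroup of the first vertex group, and $V$ means the subgroup of $A_j$.

We use two standard results.

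- Suppose a triangle of finite groups has trivial face group and connected vertex coset graphs of girth at least $8$. Then it is developable. Its colimit acts on a CAT($-1$) complex, with the prescribed stabilizers and with strict fundamental domain a hyperbolic triangle with angles $\pi/4$ [BH, II.12.28].
- Suppose a group is generated by three subgroups, any two of which, say $A$ and $B$, generate a finite group $F$ with $\|p_Ap_B-p_F\|<1/2$. Then it has property (T) [EJ, Theorem 5.9]; see also [CCKW, Section 2].

By Lemma 4, $T_j$ is hyperbolic and has property (T). Denote its CAT($-1$) complex by $X_j$.

The group algebra functor preserves colimits. So $\mathbb C[T_j]$ is the universal $*$-algebra generated by
$$C(\mathcal C)\rtimes B,\qquad C(\mathcal C)\rtimes B',\qquad\mathbb C[H],$$
with identifications along $\mathbb C[B]$, $\mathbb C[B']$, and the algebra $C(k^2)$ of functions of $c(0)$. **This description does not involve $j$.** Call the resulting algebra $\mathcal A$. Every $T_j$ is a group of unitaries in $\mathcal A$ and a linear basis of it.

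Each $A_j$ is an orthonormal basis of $L^2(k^2)$. The generating families $A_j\sqcup B\sqcup B'$ are therefore related by unitary matrices. By Lemma 1, all the canonical traces on $\mathcal A$ agree.

The group $S=\langle V,H\rangle\subset\mathcal A$ is a common subgroup of all the $T_j$.

**Lemma 5.** *The group $S$ is non-elementary and normalizes no nontrivial finite subgroup of $T_j$. In particular, $T_j$ is ICC.*

*Proof.* Let $x$ be the vertex of the base triangle fixed by $H$. The fixed set of $H$ is convex, and $H$ fixes no point of the link of $x$. So $x$ is its only fixed point.

Suppose $S$ normalizes a finite group $J$. Then $JH$ is finite and has a fixed point, which must be $x$. Thus $J$ fixes $x$, and also $vx$ for $1\ne v\in V$. The geodesic from $x$ to $vx$ consists of two altitudes meeting on the edge fixed by $A_j$. It passes through the interior of the base triangle, so $J=1$.

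In particular, $S$ is infinite and has no nontrivial finite normal subgroup. If it were virtually cyclic, it would be infinite cyclic or infinite dihedral. Neither group contains $H$. Finally, a non-elementary hyperbolic group without nontrivial finite normal subgroups is ICC. ∎

This already gives an explicit counterexample.

**Proposition 6.** *For $n=2$, so that $k=\mathbb F_{32}$, the ICC hyperbolic property (T) groups $T_1$ and $T_2$ are not isomorphic, although $L(T_1)\cong L(T_2)$.*

*Proof.* Every finite subgroup of $T_j$ fixes a vertex. So its finite subgroups of largest order are isomorphic to $F_j$. It suffices to show that $F_1\not\cong F_2$.

For $b\in k$, the number of $e\in E_j$ with $(eb)^2=1$ is the order of the kernel of the endomorphism $1+b$ of $E_j$. By duality, this is the number of $(f,g)\in\mathcal C$ with
$$f(\cdot+b)=f,\qquad g+g(\cdot+b)=\varphi_j(f^2).$$
For fixed $f$, the second equation is homogeneous when $j=1$, so it has at least as many solutions as when $j=2$. The inequality is strict for $b=0$ and $f\ne0$. Thus $F_1$ has more involutions than $F_2$. ∎

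We also need a finite quotient. Restricting characters of $\mathcal P$ to the constant functions gives a translation invariant retraction $\widehat{\mathcal P}\to B$. Hence there is a homomorphism $H\to k$, $h\mapsto\bar h$, that is the identity on both $B$ and $B'$. Let $H$ act on $E_j$ through this map. The natural inclusions of the vertex groups define a surjection
$$\rho_j:T_j\to E_j\rtimes H$$
that is injective on every vertex group.

## 5. The groups of Theorem A

A subgroup $U<T$ is *almost malnormal* if $U\cap gUg^{-1}$ is finite for all $g\notin U$. We use Dehn filling in the following form.

**Filling theorem.** *Let $U$ be a quasiconvex almost malnormal subgroup of a hyperbolic group $T$. There is a finite set $\mathcal F\subset U\setminus\{1\}$ with the following property. If $N\lhd U$ avoids $\mathcal F$, and $R$ is its normal closure in $T$, then:*

(F1) *$U/N$ embeds as an almost malnormal subgroup of $T/R$, and $T/R$ is hyperbolic if $U/N$ is;*

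(F2) *$R$ is the free product of the groups $tNt^{-1}$, where $t$ ranges over a suitable left transversal of $UR$ in $T$.*

Indeed, $T$ is hyperbolic relative to $U$ [Bo, Theorem 7.11]. Then $T/R$ is hyperbolic relative to $U/N$ by [Os, Theorem 1.1], which gives (F1). Statement (F2) is Sun's Cohen–Lyndon theorem [Su].

### 5.1. A subgroup that can be filled for all $j$

Call an element $a$ of a hyperbolic group *special* if it has infinite order and $ga^pg^{-1}=a^{\pm p}$, with $p\ne0$, implies $g\in\langle a\rangle$. In that case $\langle a\rangle$ is malnormal.

A non-elementary subgroup that normalizes no nontrivial finite subgroup contains a special element [Hu, Lemma 5.6]. By Lemma 5, we may choose $a\in S$ that is special in $T_1$.

This element is special in every $T_j$. Indeed, suppose $g\in T_j$ satisfies $ga^p=a^{\varepsilon p}g$, with $p\neq0$ and $\varepsilon=\pm1$. Expand $g$ in the basis $T_1$ of $\mathcal A$. Its finite support is invariant under $h\mapsto a^{-\varepsilon p}ha^p$. Every element of the support is fixed by a power of this map, and so belongs to $\langle a\rangle$. Thus $g\in\operatorname{span}\langle a\rangle$, which forces $g\in\langle a\rangle$.

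**Lemma 7.** *Let $T$ be hyperbolic, $E<T$ finite, $a\in T$ special, $d\in T\setminus\langle a\rangle$, and $r\ge0$. Put*
$$z_l=a^{3^{3l}m}\,d\,a^{3^{3l+1}m}\,d\,a^{3^{3l+2}m}\qquad(0\le l\le r).$$
*For all large $m$, the $z_l$ freely generate a free group $Z$, and $U=\langle E,Z\rangle$ is the free product $E*Z$. Moreover, $U$ is quasiconvex and almost malnormal in $T$.*

*Proof.* Use a Cayley graph whose generators include $a$, $d$ and $E\setminus\{1\}$. Expand a reduced word in the $z_l^{\pm1}$ and $E\setminus\{1\}$, and merge adjacent powers of $a$. The result consists of *syllables* $a^p$, with $p\in m\mathbb Z\setminus\{0\}$, separated by single letters from the finite set $\{d^{\pm1}\}\cup(E\setminus\{1\})$. This set is disjoint from $\langle a\rangle$. By uniqueness of balanced ternary expansions, the exponent $\pm3^{3l+1}m$ occurs only in the middle of $z_l^{\pm1}$, with the same sign.

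Since $a$ is special, distinct cosets of $\langle a\rangle$ have disjoint limit sets, and their neighbourhoods of any fixed radius have intersections of uniformly bounded diameter. So subpaths meeting at most two syllables are quasigeodesics with constants independent of $m$. By the local-to-global principle, for large $m$ all the paths just described are quasigeodesics with constants independent of $m$. This proves the free product assertion and quasiconvexity.

Suppose $U\cap gUg^{-1}$ is infinite. As $U$ is virtually free, this intersection contains an element of infinite order. Cyclic reduction gives two bi-infinite paths of the above form with the same endpoints at infinity. The letters $z_l^{\pm1}$ begin at points of $U$ on one path, and at points of $gU$ on the other.

The paths fellow travel with a constant independent of $m$. All syllables are long, consecutive syllables lie in different cosets of $\langle a\rangle$, and different cosets fellow travel only for bounded time. So, for large $m$, the syllables of the two paths are in an order-preserving bijection. Corresponding syllables lie in the same coset, and their endpoints are at distance bounded independently of $m$. Their exponents are multiples of $m$ with bounded difference, and hence are equal.

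A middle syllable of $z_l^{\pm1}$ on one path thus corresponds to a middle syllable of the same letter on the other. The $d^{\pm1}$-edges that follow join the same two cosets of $\langle a\rangle$. These edges coincide, because $\langle a\rangle\cap d^{\pm1}\langle a\rangle d^{\mp1}=1$. The two occurrences of $z_l^{\pm1}$ therefore begin at the same point. Hence $U\cap gU\ne\emptyset$, and $g\in U$. ∎

The group $S_0=S\cap\bigcap_j\ker\rho_j$ has finite index in $S$. Choose $d\in S_0\setminus\langle a\rangle$, and take $m$ large with $a^m\in S_0$. For any prescribed $r$, Lemma 7 gives a single free group $Z=\langle z_0,\dots,z_r\rangle<S_0$ such that
$$U_j=E_j*Z$$
is quasiconvex and almost malnormal in $T_j$ for every $j$.

### 5.2. The filling

Let $M$ be the fundamental group of a closed hyperbolic 4-manifold, with nontrivial generators $\mu_1,\dots,\mu_r$. We use this $r$ in the choice of $Z$.

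By Lemma 7 with $E=1$, the group $M$ has a malnormal quasiconvex free subgroup $\Phi$ of rank $q+1$. Denote a basis of $\Phi$ by $x_\infty$ and $x_t$, $t\in k$. Define
$$D_j=\big\langle E_j,\ s,\ x_\infty,\ x_t\ (t\in k)\ \big|\ [x_\infty,E_j]=1,\ [x_t,A_{j,t}]=1\big\rangle .$$
Thus $D_j=\mathrm{Free}(\Omega_j)\rtimes E_j$, where
$$\Omega_j=E_j\ \sqcup\ \{\infty\}\ \sqcup\ \bigsqcup_{t\in k}E_j/A_{j,t}$$
indexes the $E_j$-conjugates of $s$, $x_\infty$ and the $x_t$. In particular, $D_j$ is virtually free and contains $\Phi$. Put
$$\overline U_j=D_j*_\Phi M .$$
An amalgam of hyperbolic groups over a subgroup that is quasiconvex in both and malnormal in one is hyperbolic [KM]. So $\overline U_j$ is hyperbolic. Also $\overline U_j=P_j*\langle s\rangle$, where $P_j=\langle E_j,M\rangle$.

For an integer $L$, define a surjection $\psi_j:U_j\to\overline U_j$ by
$$\psi_j|_{E_j}=\mathrm{id},\qquad \psi_j(z_0)=s,\qquad\psi_j(z_l)=s^{lL}\mu_ls^{-lL}\quad(1\le l\le r).$$
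Every fixed $u\ne1$ in $U_j$ has nontrivial image for large $L$. This is clear if its exponent sum in $z_0$ is nonzero. Otherwise, for large $L$, it lies in the free product of the groups $z_0^iE_jz_0^{-i}$ and $z_0^i\langle z_l\rangle z_0^{-i}$, with $|i|<L/2$ and $l\geq1$. These groups map injectively into distinct free factors $s^pP_js^{-p}$ of the normal closure of $P_j$.

Fix $L$ so large that the filling theorem applies to $N_j=\ker\psi_j$ for every $j$. Let $R_j$ be the normal closure of $N_j$ in $T_j$, and define
$$G_j=T_j/R_j .$$
The group $G_j$ has property (T), and it is hyperbolic by (F1). A finite normal subgroup of $G_j$ centralizes a finite index subgroup of $\overline U_j$, so it lies in $\overline U_j$ by almost malnormality. It is then trivial, since $\overline U_j$ is a nontrivial free product. Hence $G_j$ is ICC.

**Proof of Theorem A(1).** The restriction $\psi_j|_Z:Z\to M*\langle s\rangle$ is surjective and independent of $j$. Choose lifts $\tilde x_\infty,\tilde x_t\in Z$ of the basis of $\Phi$. The group $N_j$ is normally generated by
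$$\ker(\psi_j|_Z),\qquad[\tilde x_\infty,E_j],\qquad[\tilde x_t,A_{j,t}]\quad(t\in k).$$
So $\mathbb C[G_j]$ is the quotient of $\mathcal A$ by the following relations, where $C(\mathcal C)$ lies in the first vertex algebra:

- $z=1$ for every $z\in\ker(Z\to M*\langle s\rangle)$;
- $\tilde x_\infty$ commutes with $C(\mathcal C)$;
- $\tilde x_t$ commutes with all functions of $c(t)$.

These relations do not involve $j$. Thus the $G_j$ are bases of the same $*$-algebra. Lemma 1, applied to the images of $A_j\sqcup B\sqcup B'$, shows that their canonical traces agree. ∎

Since $\rho_j$ kills $Z$, it kills $N_j$ and descends to $G_j$. Put
$$K_j=\ker(\rho_j:G_j\to E_j\rtimes H).$$

## 6. The groups are not quasi-isometric

In the next two lemmas we omit the index $j$. The first uses the Cohen–Lyndon property in the manner of [PS].

**Lemma 8.** *The group $G$ acts properly and cocompactly on a contractible 4-dimensional complex $\mathcal X$. All cells of dimension at least $3$ lie in disjoint copies $g\mathbb H^4$ of hyperbolic space, indexed by $gM\in G/M$. The subgroup $K$ acts freely. In particular, $K$ is torsion-free and has a finite classifying space.*

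*Proof.* The group $D$ is a multiple HNN extension of $E$. It therefore acts cocompactly on a tree whose vertex stabilizers are the conjugates of $E$.

The tree of spaces for $\overline U=D*_\Phi M$ is a contractible cocompact $\overline U$-complex $\mathcal E$. It is built from copies of this tree, triangulated copies of $\mathbb H^4$, and copies of $(\text{Cayley tree of }\Phi)\times[0,1]$. All its cell stabilizers are conjugate into $E$.

Let $\mathcal Y$ be the Bass–Serre tree of $U=E*Z$ with vertex set $U/E$ and trivial edge stabilizers. Since $E$ fixes a vertex in both $X$ and $\mathcal E$, there are $U$-equivariant cellular maps $\mathcal Y\to X$ and $\mathcal Y\to\mathcal E$. Since $R<\ker\rho$, the group $R$ acts freely on $X$, and $N$ acts freely on $\mathcal Y$. Define $\mathcal X$ as the double mapping cylinder of
$$R\backslash X\ \longleftarrow\ G\times_{\overline U}(N\backslash\mathcal Y)\ \longrightarrow\ G\times_{\overline U}\mathcal E .$$

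Up to homotopy, $\mathcal X$ is obtained from the aspherical complex $R\backslash X$ by coning off one copy of the graph $N\backslash\mathcal Y$ for each coset in $G/\overline U=T/UR$. By (F2), these graphs, joined to a base point by suitable paths, form a wedge that maps to $R\backslash X$ by a homotopy equivalence. Hence $\mathcal X$ is contractible.

The statements about cells and cocompactness follow from the construction. Every cell stabilizer is conjugate into the image of a vertex group of $T$, on which $\rho$ is injective. So $K$ acts freely. ∎

**Lemma 9.**

(a) *All the groups $eMe^{-1}$, $e\in E$, contain $x_\infty$. For $e\ne e'$, the intersection $eMe^{-1}\cap e'Me'^{-1}$ is free of rank $2$ if $e,e'$ are adjacent in $\Delta$, and of rank $1$ otherwise.*

(b) *If the stabilizers of a family of points of $G/M$ have infinite intersection, then the family is contained in $\{geM:e\in E\}$ for some $g\in G$.*

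*Proof.* (a) Put $\Omega_e=\{\infty\}\cup\{eA_t:t\in k\}\subset\Omega$, so that $e\Phi e^{-1}=\mathrm{Free}(\Omega_e)$. In the Bass–Serre tree of $D*_\Phi M$, the vertices $eM$ are distinct neighbours of the vertex $D$. Therefore
$$eMe^{-1}\cap e'Me'^{-1}=\mathrm{Free}(\Omega_e\cap\Omega_{e'}).$$
Its rank is $1+|\{t:e^{-1}e'\in A_t\}|$, and Lemma 2(a) gives the assertion.

(b) We may assume the family has at least two members. By almost malnormality of $\overline U$, we may translate it into $\overline U/M$ and view it as a set of vertices of the same tree.

Since $\Phi$ is malnormal in $M$, no nontrivial element fixes two edges at an $M$-vertex. Any two members of the family are therefore at distance $2$. So all are adjacent to one vertex, which we translate to $D$.

The members now have the form $weM$, with $w\in\mathrm{Free}(\Omega)$ and $e\in E$. Their common stabilizer is the intersection of the corresponding groups $w\,\mathrm{Free}(\Omega_e)\,w^{-1}$. Take a nontrivial element of this intersection. Its axis in the Cayley tree of $\mathrm{Free}(\Omega)$ lies in each of the subtrees spanned by $w\,\mathrm{Free}(\Omega_e)$. If $w_0$ is a vertex of the axis, then $weM=w_0eM$ for every member of the family. ∎

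**Lemma 10.** *A quasi-isometry $f:G_i\to G_j$ takes every left coset of $M$ to within finite Hausdorff distance of a left coset of $M$.*

*Proof.* The complexes $\mathcal X_i,\mathcal X_j$ are universal covers of finite aspherical complexes, so they are uniformly contractible. By induction on skeleta, we may realize $f$ and a coarse inverse $f'$ by proper cellular maps, up to bounded distance. In the same way, $f'f$ is cellularly homotopic to the identity with uniformly bounded tracks.

Use locally finite cellular chains with coefficients in $\mathbb F_2$. By Lemma 8, the 4-cycles are precisely the possibly infinite sums of the fundamental cycles $[g\mathbb H^4]$. There are no 5-cells, so $f'_\#f_\#$ is the identity on 4-cycles.

Write $f_\#[g\mathbb H^4]=\sum_{hM\in I}[h\mathbb H^4]$. Each $h\mathbb H^4$ in this sum lies in a bounded neighbourhood of $f(g\mathbb H^4)$. Moreover,
$$[g\mathbb H^4]=\sum_{hM\in I}f'_\#[h\mathbb H^4].$$
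This is a locally finite sum of cycles, so $[g\mathbb H^4]$ occurs in one of its terms. For the corresponding $h$, the set $g\mathbb H^4$ lies in a bounded neighbourhood of $f'(h\mathbb H^4)$. The two inclusions prove the lemma. ∎

**Proof of Theorem A(2).** Let $f:G_i\to G_j$ be a quasi-isometry. For $e\in E_i$, choose $g_eM$ at finite Hausdorff distance from $f(eM)$.

In a finitely generated group, the intersection of sufficiently large neighbourhoods of finitely many cosets $g_lM$ is at finite Hausdorff distance from $\bigcap_l g_lMg_l^{-1}$ [MSW, Lemma 2.2]. Consequently, for every nonempty $I\subset E_i$, the groups
$$\bigcap_{e\in I}eMe^{-1}\qquad\text{and}\qquad\bigcap_{e\in I}g_eMg_e^{-1}$$
are coarsely equivalent.

Take $I=E_i$. The first group is infinite by Lemma 9(a). By Lemma 9(b), there are $g\in G_j$ and a map $\sigma:E_i\to E_j$ with $g_eM=g\sigma(e)M$.

Now take $|I|=2$. The groups $M$, $\mathbb Z$ and the free group of rank $2$ have different numbers of ends, so they are pairwise coarsely inequivalent. Lemma 9(a) shows that $\sigma$ is injective and preserves both adjacency and non-adjacency. Since $|E_i|=|E_j|$, it is an isomorphism $\Delta_i\to\Delta_j$. Lemma 3 gives $i=j$. ∎

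By Lemma 8, each $G_j$ is virtually torsion-free. This completes the proof of Theorem A. The groups $K_j$ prove Corollary C.

## 7. Torsion-free groups: proof of Theorem B

### 7.1. Automorphisms of a common subalgebra

Let $J_j=\rho_j^{-1}(E_j)<G_j$. It is the kernel of a retraction $G_j\to H$, and is generated by the groups $hA_jh^{-1}$, $h\in H$.

For $\xi\in C(k^2)=\mathbb C[A_j]$, put $\iota_h(\xi)=h\xi h^{-1}$. The von Neumann algebra $\mathcal N$ generated by these elements is independent of $j$, and equals $L(J_j)$ for every $j$.

For $c\in\mathcal C$, the map $g\mapsto\rho_j(g)(c)$ is a character of $J_j$. Multiplication by this character defines a trace-preserving automorphism of $\mathcal N$. On the generators it is
$$\iota_h(\xi)\longmapsto\iota_h\big(\xi(\,\cdot+_jc(\bar h))\big),\tag{1}$$
as one checks for $\xi\in A_j$.

### 7.2. Lifting the group laws

Choose an $\mathbb F_2$-basis $f_1,\dots,f_m$ of $\mathcal P$. Note that $m\ge3$. Let $\mathrm{Sym}^d$ be the space of real homogeneous polynomials of degree $d$ in $m$ variables. Put
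$$Y=\mathrm{Sym}^1\times(\mathrm{Sym}^2)^n,$$
and let $Y_{\mathbb Z}$ consist of the points with integer coefficients. Give $Y$ Lebesgue measure in these coordinates. Define
$$(x,y)+_j(x',y')=(x+x',\ y+y'+(xx')\mathbf e_j),$$
where $\mathbf e_j$ indicates the $j$-th copy of $\mathrm{Sym}^2$.

The map $(x,y)\mapsto(x,y-\tfrac12x^2\mathbf e_j)$ is a measure-preserving, $\mathrm{SL}_m(\mathbb R)$-equivariant isomorphism from $(Y,+_j)$ to the vector group $Y$. Let $\Lambda_j$ be the lattice $(Y_{\mathbb Z},+_j)$, acting on $Y$ by $+_j$-translations. The half-open unit cube is a fundamental domain for every $\Lambda_j$: reduce first $x$ and then $y$.

For an integer polynomial $u$ and $t\in k$, write $u(t)=u(f_1(t),\dots,f_m(t))\in k$. Define
$$\pi_t:Y_{\mathbb Z}\to k^2,\qquad \pi_t(x,y)=\Big(x(t),\ \sum_{i=1}^n\varphi_i(y_i(t))\Big).$$
Each $\pi_t$ is a surjective homomorphism for every law $+_j$. By the definition of $\mathcal Q$, the map $\pi=(\pi_t)_{t\in k}$ takes $Y_{\mathbb Z}$ onto $\mathcal C$.

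Let $\Gamma$ be the principal congruence subgroup of level $4$ in $\mathrm{SL}_m(\mathbb Z)$. Let $W$ be the group of $n$-tuples $(w_i)$ of integer linear forms with $\sum_iw_i=0$. It acts on $Y$ by
$$(x,y)\mapsto\big(x,(y_i+w_ix)_i\big).$$
The group $Q=W\rtimes\Gamma$ acts by automorphisms of every $(Y,+_j)$, preserving $Y_{\mathbb Z}$ and the measure.

Translations by $(w,z)$ for the laws $+_j$ and $+_i$ differ by the element $w(\mathbf e_j-\mathbf e_i)$ of $W$, and such elements generate $W$. Therefore the transformation group
$$\Pi=\Lambda_j\rtimes Q$$
is independent of $j$, and is generated by $\Gamma,\Lambda_1,\dots,\Lambda_n$.

Each of these generators descends through $\pi_t$ to a permutation of $k^2$, with $\Gamma$ acting trivially. So every $\gamma\in\Pi$ descends to a permutation $\gamma_t$. There is a trace-preserving action $\alpha$ of $\Pi$ on $\mathcal N$ with
$$\alpha_\gamma(\iota_h(\xi))=\iota_h(\xi\circ\gamma_{\bar h}^{-1}).$$
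Indeed, the required automorphisms exist for the generators by (1). They satisfy the relations of $\Pi$ because the $\iota_h(\xi)$ generate $\mathcal N$.

If $\gamma\in Q$, then $\gamma_t$ is an automorphism of every $(k^2,+_j)$. Hence $\alpha_\gamma(J_j)=J_j$.

### 7.3. The common factor

Let $\Pi$ act diagonally on $\mathcal B=L^\infty(Y)\,\overline\otimes\,\mathcal N$, and denote this action also by $\alpha$. Let $p\in\mathcal B$ be the indicator function of the unit cube. It has trace $1$. The tracial von Neumann algebra
$$\mathcal M=p(\mathcal B\rtimes\Pi)p$$
does not depend on $j$.

Let $\widetilde J_j$ be the group of $\Lambda_j$-invariant unitaries $\chi\otimes g$, where $\chi$ is a continuous character of $(Y,+_j)$ and $g\in J_j$. Explicitly, invariance means
$$\chi(\lambda)\,\rho_j(g)(\pi(\lambda))=1\qquad(\lambda\in Y_{\mathbb Z}).\tag{2}$$
The group $Q$ preserves $\widetilde J_j$. The groups of Theorem B are
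$$\widetilde G_j=\widetilde J_j\rtimes Q .$$

**Lemma 11.** *$L(\widetilde G_j)\cong\mathcal M$ for every $j$.*

*Proof.* For fixed $g$, the solutions $\chi$ of (2) form a coset of the dual lattice $\Lambda_j^\perp$. They restrict to an orthonormal basis of $L^2$ of the cube. Hence $p\widetilde J_j$ is an orthonormal basis of $L^2(p\mathcal B)$, and it generates $p\mathcal B$.

Let $u_\gamma$, $\gamma\in\Pi$, be the canonical unitaries of the crossed product. For $\gamma\in Q$, put
$$v_\gamma=\sum_{\lambda\in\Lambda_j}p\,u_{\lambda\gamma}\,p .$$
Since $\Lambda_j\gamma=\gamma\Lambda_j$ and the cube is a fundamental domain, the initial projections of the summands partition $p$, and so do their final projections. Thus $v_\gamma$ is a unitary in $\mathcal M$. Using $\sum_\lambda\alpha_{\lambda\gamma}(p)=1$, we obtain
$$v_\gamma v_{\gamma'}=v_{\gamma\gamma'},\qquad v_\gamma(pb)v_\gamma^*=p\,\alpha_\gamma(b)\qquad(b\in\widetilde J_j).$$
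So $(b,\gamma)\mapsto pb\,v_\gamma$ is a unitary representation of $\widetilde G_j$ in $\mathcal M$. Its trace vanishes when $\gamma\ne1$, and also when $\gamma=1$ and $b\ne1$. Its image generates $\mathcal M$, because
$$p\,u_{\lambda\gamma}\,p=p\,\alpha_{\lambda\gamma}(p)\,v_\gamma .$$
It therefore extends to the required isomorphism. ∎

### 7.4. Properties of the groups

**Finite classifying spaces.** By (2) and surjectivity of $\pi$, the homomorphism $\chi\otimes g\mapsto\chi$ on $\widetilde J_j$ has kernel $K_j$. Its image is a lattice in a real vector space. Thus $\widetilde G_j$ is an iterated extension of $K_j$, two free abelian groups of finite rank, and $\Gamma$.

Each of these groups has a finite classifying space. For $K_j$ this is Lemma 8, and for $\Gamma$ it is the Borel–Serre theorem for torsion-free arithmetic groups. So $\widetilde G_j$ has one too. In particular, it is torsion-free and finitely presented.

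**Property (T).** The group $2W\rtimes\Gamma$ acts trivially on $\mathcal N$. Hence $\widetilde G_j$ has the finite index subgroup
$$K_j\times O_j,\qquad O_j=\Lambda_j^\perp\rtimes(2W\rtimes\Gamma).$$
Both $\Lambda_j^\perp$ and $2W$ are $\Gamma$-invariant lattices in real representations of $\mathrm{SL}_m(\mathbb R)$ without nonzero fixed vectors.

For any such representation $\mathsf V$, the group $\mathsf V\rtimes\mathrm{SL}_m(\mathbb R)$ has property (T). Indeed, $\mathrm{SL}_m(\mathbb R)$ has property (T). By Mautner's lemma, a vector that it fixes in a unitary representation of the semidirect product is also fixed by the nonzero weight spaces of $\mathsf V$. Their translates span $\mathsf V$.

The lattices $\Lambda_j^\perp\rtimes\Gamma$ and $2W\rtimes\Gamma$ therefore have property (T). So the pair $(O_j,\Lambda_j^\perp)$ has relative property (T), and the quotient $O_j/\Lambda_j^\perp$ has property (T). Hence $O_j$ has property (T). Since $K_j$ has it too, so does $\widetilde G_j$.

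**Infinite conjugacy classes.** The group $\Gamma$ is ICC. By Zariski density, every nonzero element of $2W$ or $\Lambda_j^\perp$ has an infinite $\Gamma$-orbit. Thus $O_j$ is ICC, and so is $K_j\times O_j$. The elements of $\widetilde G_j$ with finite conjugacy class therefore form a finite subgroup. This subgroup is trivial, since $\widetilde G_j$ is torsion-free.

**Non-commensurability.** We first show that every homomorphism from a finite index subgroup $O<O_i$ to $K_j$ is trivial. By property (T), a nontrivial image would be a non-elementary subgroup of the torsion-free hyperbolic group $K_j$. Such a subgroup has no nontrivial nilpotent normal subgroup.

The homomorphism would therefore kill $O\cap(\Lambda_i^\perp\rtimes2W)$ and factor through a finite index subgroup of $\mathrm{SL}_m(\mathbb Z)$. By Margulis' normal subgroup theorem, the induced map would have finite kernel. This is impossible, because $K_j$ does not contain $\mathbb Z^2$.

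Now suppose $\widetilde G_i$ and $\widetilde G_j$ are commensurable. There is then an isomorphism between finite index subgroups $\Sigma_i<K_i\times O_i$ and $\Sigma_j<K_j\times O_j$. Applying the preceding observation to this isomorphism and its inverse shows that it takes $\Sigma_i\cap O_i$ onto $\Sigma_j\cap O_j$. It thus induces an isomorphism between finite index subgroups of $K_i$ and $K_j$. Theorem A(2) gives $i=j$.

Together with Lemma 11, this proves Theorem B. ∎
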